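\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\sA}{\mathscr A}
\newcommand{\sE}{\mathscr E}
\newcommand{\sS}{\mathscr S}
\newcommand{\sT}{\mathscr T}
\newcommand{\sV}{\mathscr V}
\newcommand{\sX}{\mathscr X}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\tor}{\mathrm{tor}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\length}{length}

\begin{document}
\title{Mod $p$ unlikely intersections, uniformly in $p$}
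\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a subvariety of a Siegel modular variety. We show that the loci swept out by positive dimensional unlikely intersections of $V$ commute, on the ordinary stratum, with reduction modulo every large prime, although the individual intersections in characteristic $p$ do not form finitely many families. This yields Ax--Schanuel and geometric Zilber--Pink theorems in every characteristic that is large in terms of the degree. We then prove an Andr\'e--Oort theorem for points modulo $p^k$. The exponent $k$ depends neither on $p$ nor on the way the subvariety is lifted from characteristic $p$.
\end{abstract}
\maketitle

\section{Introduction}

The Andr\'e--Oort and Zilber--Pink conjectures describe how a subvariety of a Shimura variety meets the special subvarieties. Their direct translations to characteristic $p$ are false, because every point over a finite field is special. Jiang \cite{J1} therefore formulated an Andr\'e--Oort conjecture for positive dimensional special subvarieties of the ordinary locus. He related it to Chai's Tate-linear conjecture \cite{Ch} and to conjectures of Mumford--Tate and Ax--Schanuel type, and he proved all four for products of GSpin Shimura varieties. Further cases are in \cite{J2}.

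These statements concern one prime at a time, and they discard points. We address two questions that they leave aside.
\begin{itemize}
\item If $V$ is defined in characteristic $0$, can its reductions acquire unlikely intersections in places where $V$ has none?
\item Modulo which power of $p$ does the Andr\'e--Oort conjecture for points become true?
\end{itemize}

Let $\sA$ be the moduli scheme over $\bZ[1/N]$ of principally polarized abelian varieties of dimension $g$ with level $N\geq3$. Put $n=g(g+1)/2$ and $\bF=\overline{\bF}_p$. Every Shimura variety of Hodge type has a finite map to such a space. A subvariety of $\sA_\bF$ is \textbf{special} if it is an irreducible component of the reduction of a special subvariety of $\sA_{\overline\bQ}$ at some place above $p$.

\subsection{Main results I: reduction of the Zilber--Pink loci}

The \textbf{defect} of an irreducible subvariety $Z$ is the minimum of $\dim S-\dim Z$ over all $S\supseteq Z$. Here $S$ runs over the weakly special subvarieties if $Z\subseteq\sA_\bC$, and over the special subvarieties if $Z\subseteq \sA_\bF$. For a closed subscheme $X$ over either field, and for $1\leq z\leq n$ and $0\leq e\leq n$, set
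\[
X[z,e]=\bigcup\{Z\subseteq X\text{ closed irreducible}:\ \dim Z\geq z,\ \text{and $Z$ has defect}\leq e\}.
\]
Thus $X[1,0]$ is the union of the positive dimensional (weakly) special subvarieties of $X$. Over $\bC$ these sets are known to be Zariski closed.

\begin{theorem}\label{A}
Let $V\subseteq\sA_{\overline\bQ}$ be a closed subvariety. For all large $p$, all places above $p$, and all $z,e$,
\[
(V_\bF)[z,e]^{\ord}=\big(V[z,e]\big)_\bF^{\ord}.
\]
\end{theorem}

It is essential to state this for the loci and not for their members. We suppress level structures in the examples.

\begin{example}
Let $C\subseteq Y(1)^2$ be a geometrically irreducible curve over $\bQ$ that is not weakly special, and let $V=C\times C$. For each $a$, the graph of the $p^a$-Frobenius of $C_\bF$ lies on the special surface $\{(x,y,x^{p^a},y^{p^a})\}$. By Theorem~\ref{A}, $V_\bF$ has defect $2$ for large $p$. So these graphs are maximal among the subvarieties of defect at most $1$, and their degrees are unbounded. This cannot happen over $\bC$ (Theorem~\ref{finite}). Nevertheless each graph lies in the reduction of $V[1,1]$, which is all of $V$ because of the curves $C\times\{c\}$.
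\end{example}

Fix a projective embedding of $\sA$. A closed subscheme of $\sA_\bF$ has \textbf{complexity at most $\delta$} if it is cut out by forms of degree at most $\delta$. Recall that the completion $\sA_\bF^{/x}$ at an ordinary point is a formal torus.

\begin{theorem}[Ax--Schanuel and geometric Zilber--Pink in large characteristic]\label{B}
For every $\delta$ there are integers $p_0$ and $r$ with the following property. Let $p>p_0$, let $X\subseteq\sA_\bF$ have complexity at most $\delta$, and let $x\in X^{\ord}(\bF)$. Then the following are equivalent.
\begin{enumerate}
\item[(a)] $x\in X[z,e]$.
\item[(b)] For some formal subtorus $\sT\subseteq\sA_\bF^{/x}$, the intersection $X^{/x}\cap\sT$ has dimension at least $d:=\max(z,\dim\sT-e)$.
\item[(c)] For some formal subtorus $\sT$, with $d$ as in \textup{(b)}, the $j$-th infinitesimal neighborhood of $x$ in $X^{/x}\cap\sT$ has length at least $\binom{j+d}{d}$ for all $j\leq r$.
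\end{enumerate}
Moreover, $X[z,e]^{\ord}$ is the ordinary part of a closed subscheme whose complexity is bounded in terms of $\delta$.
\end{theorem}

No bound is imposed on the degrees of the special subvarieties in (a), and the intersection in (b) need not be algebraic.

\begin{corollary}\label{C}
\leavevmode
\begin{enumerate}
\item Let $V\subsetneq\sA_{\overline\bQ}$ be irreducible of dimension $<n$ and not contained in a special subvariety of dimension $<n$. There is a proper closed $\Sigma\subsetneq V$ such that, for all large $p$ and all special $S\subseteq\sA_\bF$, every component of $(V_\bF\cap S)^{\ord}$ of dimension greater than $\max(0,\dim V+\dim S-n)$ lies in $\Sigma_\bF$.
\item Let $p>p_0$, and let $X\subseteq\sA_\bF$ be irreducible of complexity at most $\delta$. If $X[1,0]^{\ord}$ is dense in $X$, then $X$ is the image under a finite map of a product $\sS_{1,\bF}\times X_2$, where $\sS_{1,\bF}$ is the reduction of a positive dimensional connected Shimura variety. That Shimura variety and the map come from a finite list depending only on $\delta$.
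\end{enumerate}
\end{corollary}

Part (1) applies to the Torelli locus for $g\geq4$. Part (2) is the product decomposition predicted by \cite[Conjecture 1.2]{J1}, in the range $p>p_0$.

\subsection{Main results II: Andr\'e--Oort for points modulo $p^k$}

Let $W=W(\bF)$. For $X\subseteq\sA_\bF$, let $X^{\tor}$ be the set of ordinary points $x$ at which $X^{/x}$ contains a one dimensional formal subtorus. We say that an integral point of $\sA$ \textbf{lies on} a closed subscheme $\sX\subseteq\sA_{W/p^k}$ if its reduction modulo $p^k$ factors through $\sX$.

\begin{theorem}\label{D}
For every $\delta$ there are integers $k$ and $p_0$ with the following property. Let $p\nmid 2N$, and let $\sX\subseteq\sA_{W/p^k}$ be any closed subscheme whose special fiber $X$ has complexity at most $\delta$.
\begin{enumerate}
\item The set $X^{\tor}$ is closed in $X^{\ord}$. Only finitely many points of $X^{\ord}\smallsetminus X^{\tor}$ have their canonical lift on $\sX$.
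\item Suppose $p>p_0$. Then $X^{\tor}=X[1,0]^{\ord}$. Among the CM points with ordinary reduction that lie on $\sX$, only finitely many reduce to a point outside $X[1,0]$, and those are canonical lifts.
\end{enumerate}
\end{theorem}

For instance, suppose $V\subseteq\sA_{\overline\bQ}$ contains no positive dimensional weakly special subvariety. Then there is a single $k$ such that, for every large $p$, only finitely many CM points with ordinary reduction satisfy the equations of $V$ modulo $p^k$. The exponent does have to grow with $\delta$.

\begin{example}
For $m\geq2$, let $V\subseteq Y(1)^3$ be the surface $x_3-x_2=(x_2-x_1-1)^m$. It is not a cylinder, so $V[1,0]$ is a finite union of weakly special curves. The curve $x_3=x_2=x_1+1$ is not among them. Yet the canonical lift of every ordinary point of this curve lies on $V$ modulo $p^m$.
\end{example}

\subsubsection*{What is not proved}
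Our results fall short of Jiang's conjectures for a fixed prime and subvarieties of arbitrary degree, and they do not touch the Mumford--Tate conjecture over number fields. We do not make $p_0$, $r$ or $k$ explicit. Theorem~\ref{A} itself must exclude some primes: the curve $y=x^p$ is not weakly special over $\bC$, but it is special modulo $p$.

\subsection{Proof strategies and earlier work}

Up to order $p-1$, the period map at an ordinary point is the logarithm of the Serre--Tate coordinates. A formal subtorus therefore looks like a linear subspace to that order, however large the special subvariety it comes from. Linear subspaces form one algebraic family over $\bZ$. The complex Ax--Schanuel theorem \cite{MPT} and the Noetherian property reduce the question to a statement about jets of fixed order, and such a statement spreads out.

The idea of carrying Ax--Schanuel to large characteristic through jets of period maps is due to Urbanik \cite{Ur}. He proved a non-density criterion for ordinary cycle loci, under a condition on the level of the Hodge filtration. Binyamini and Daw \cite{BD} used differential equations to determine the complex weakly optimal loci. Theorems~\ref{A} and~\ref{B} identify the loci exactly, for every dimension and defect.

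Theorem~\ref{D} rests in addition on Lemma~\ref{key}. If a function vanishes modulo $p^k$ at the canonical lifts of the points of a curve, then one of its invariant derivatives does so modulo about $p^{k/2}$. Iterating produces a long jet of a subtorus inside the special fiber.

Congruences modulo $p^2$ were used by Raynaud \cite{Ra} and Buium \cite{Bu} for torsion points, and by Dwork and Ogus \cite{DO} for canonical lifts of Jacobians. For a fixed prime, Moonen \cite{Mo2} proved the Andr\'e--Oort conjecture for canonical lifts, Scanlon \cite{Sc} treated the universal abelian variety, and Qiu \cite{Qiu} proved a Tate--Voloch theorem for ordinary CM points. In Theorem~\ref{D} the precision does not depend on $p$, and $\sX$ need not lift to characteristic $0$.

\subsection{Organization of the paper}
In \S\ref{s2} we collect the results that we quote. In \S\ref{s3} we construct period jets. We prove Theorems~\ref{A} and~\ref{B} and Corollary~\ref{C} in \S\ref{s4}, and Theorem~\ref{D} in \S\ref{s5}.

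\subsection{Notations and conventions}
The integers $g,N$ and the projective embedding are fixed, and all constants may depend on them. The prime $p$ does not divide $2N$. We write $\overline W$ for the integral closure of $W$ in an algebraic closure of $W[1/p]$, and $Y^{/x}$ for the completion of $Y$ at $x$. Loci such as $X[z,e]$ are regarded as sets of closed points.

\section{Preliminaries}\label{s2}

\subsection{Weakly special subvarieties}

Let $\pi:D\to\sA_\bC$ be the uniformization of a component by the Siegel space. We view $D$ inside the Grassmannian of $g$-planes in $\bC^{2g}$. For an irreducible $Z\subseteq\sA_\bC$, let $\langle Z\rangle$ be the smallest weakly special subvariety containing it. A weakly special subvariety is special if it contains a CM point \cite[Theorem 4.3]{Mo1}.

\begin{theorem}[{\cite[Theorem 1.1]{MPT}; see \cite{Gao} for this form}]\label{AS}
Let $Y\subseteq D$ be an irreducible analytic subset, and let $Z$ be the Zariski closure of $\pi(Y)$. Then
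$\dim\langle Z\rangle-\dim Z\leq\dim Y^{\mathrm{Zar}}-\dim Y$.
\end{theorem}

Take a Shimura subdatum, write its adjoint as a product of two factors, and choose sufficiently small congruence subgroups. This gives a finite morphism
\[
\iota:S_1\times S_2\longrightarrow\sA_\bC
\]
from a product of smooth connected Shimura varieties, either of which may be a point. We call $\iota$ a \textbf{splitting}. Its image is special, and each $\iota(S_1\times\{s\})$ is weakly special.

An irreducible $Z\subseteq V$ is \textbf{weakly optimal} if every strictly larger irreducible subvariety of $V$ has strictly larger defect.

\begin{theorem}[{\cite[Proposition 6.3]{DR} together with \cite{MPT}; also \cite{Gao}}]\label{finite}
For every closed $V\subseteq\sA_\bC$ there is a finite set $\mathbf I$ of splittings such that, for every weakly optimal $Z\subseteq V$, we have $\langle Z\rangle=\iota(S_1\times\{s\})$ for some $\iota\in\mathbf I$ and $s\in S_2(\bC)$.
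\end{theorem}

Splittings are defined over $\overline\bQ$. We spread those in $\mathbf I$ out to finite morphisms $\iota:\sS_1\times\sS_2\to\sA_O$ over a ring $O=O_L[1/m]$, with $L$ a number field. We choose $m$ so that $O$ is \'etale over $\bZ$ and the $\sS_i$ are smooth with geometrically irreducible fibers.

Let $R$ be a Noetherian $O$-algebra and $\sV\subseteq\sA_R$ a closed subscheme. Let $\sE_\iota\subseteq\iota^{-1}\sV$ be the set of points at which the fiber of $\iota^{-1}\sV\to\sS_{2,R}$ has dimension at least $\max(z,\dim S_1-e)$. Put
\begin{equation}\label{model}
\sV_{z,e}=\bigcup_{\iota\in\mathbf I}\iota(\sE_\iota).
\end{equation}
This set is closed, because fiber dimension is upper semicontinuous and $\iota$ is finite. Its formation commutes with base change in $R$.

\begin{lemma}\label{generic}
If $\mathbf I$ is attached to $V$ as in Theorem~\ref{finite}, then $V_{z,e}=V[z,e]$.
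\end{lemma}
\begin{proof}
A point of $\sE_\iota$ lies on a component of a fiber of dimension at least $\max(z,\dim S_1-e)$. The image of this component has dimension at least $z$ and defect at most $e$.

Conversely, a subvariety of $V$ of dimension at least $z$ and defect at most $e$ is contained in a weakly optimal $Z$ with the same two properties. Write $\langle Z\rangle=\iota(S_1\times\{s\})$. Some irreducible $Z'\subseteq S_1\times\{s\}$ maps finitely onto $Z$. Then $\dim Z'\geq\max(z,\dim S_1-e)$, so $Z'\subseteq\sE_\iota$.
\end{proof}

\subsection{Canonical coordinates}

Let $x\in\sA^{\ord}(\bF)$. We use the following standard facts.

\begin{enumerate}
\item[(ST1)] $\sA_W^{/x}$ is the subtorus $q_{ij}=q_{ji}$ of a formal torus with coordinates $q_{ij}$, $1\leq i,j\leq g$ \cite{Ka}. Its identity is the canonical lift, and its torsion points are exactly the CM lifts of $x$ \cite{Mo2}.
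\item[(ST2)] On $\sA_W^{/x}$, the bundle $\mathcal H=H^1_{\mathrm{dR}}$ has a basis $a_1,\dots,a_g,b_1,\dots,b_g$ such that the $b_i$ span the Hodge bundle $\mathcal F$, and
$\nabla a_i=0$, $\nabla b_i=\sum_j a_j\otimes d\log q_{ij}$ \cite[\S\S3.7, 4.3]{Ka}.
\item[(ST3)] Division by the canonical subgroup defines a lift $\varphi$ of the absolute Frobenius to the $p$-adic completion of the ordinary locus over $W$. It satisfies $\varphi(q_{ij})=q_{ij}^p$ \cite[\S4.1]{Ka}, \cite{Mo2}.
\item[(ST4)] The tori $\sA_\bF^{/x}$ are the fibers of a formal torus over $\sA_\bF^{\ord}$, namely the completion of $\sA_\bF^{\ord}\times\sA_\bF^{\ord}$ along the diagonal. Its cocharacters form a lisse $\bZ_p$-sheaf $\mathscr C$ \cite{Ch}, \cite[\S6.2]{J1}.
\end{enumerate}

\begin{theorem}[{\cite[Theorem 3.7]{No}; also \cite{Mo2}}]\label{Noot}
Let $S$ be a special subvariety whose closure in $\sA_{\overline W}$ contains the ordinary point $x$. Over a finite extension of $W$, the completion of this closure at $x$ is a finite union of torsion translates of formal subtori of relative dimension $\dim S$.
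\end{theorem}

\begin{lemma}\label{fiber}
Fix $O\to\bF$ and $\iota\in\mathbf I$. Let $y=(y_1,y_2)\in(\sS_1\times\sS_2)(\bF)$, and suppose that $x=\iota(y)$ is ordinary. Then $\iota(\sS_{1,\bF}\times\{y_2\})$ is special.
\end{lemma}
\begin{proof}
Lift $O\to\bF$ to $O\to W$. Work over a finite extension $W'$ of $W$ as in Theorem~\ref{Noot} for $S=\iota(S_1\times S_2)$. The completion of $(\sS_1\times\sS_2)_{W'}$ at $y$ is irreducible of dimension $\dim S+1$, and it is finite over the completion at $x$ of the closure of $S$. So it maps onto an irreducible component of the latter. That component contains a torsion point. Hence $y$ lifts to a $\overline W$-point $(\tilde y_1,\tilde y_2)$ whose image is a CM point.

This point is algebraic, since $\iota$ is finite. The weakly special subvariety $\iota(S_1\times\{\tilde y_2\})$ contains a CM point, so it is special. Its reduction has dimension $\dim S_1$. By flatness of $\sS_1$, the reduction contains $\iota(\sS_{1,\bF}\times\{y_2\})$, which is closed and irreducible of the same dimension.
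\end{proof}

\section{Period jets}\label{s3}

\subsection{The construction}
Let $B$ be a scheme on which $N\cdot r!$ is invertible, and let $x\in\sA(B)$. Let $I$ be the ideal of the section $x$ in $\sA_B$, and let $x_r$ be the subscheme defined by $I^{r+1}$.

Every local section of $\mathcal H_x$ extends uniquely to a section $\eta$ of $\mathcal H|_{x_r}$ with $\nabla\eta\equiv0\pmod{I^r}$. Indeed, take local coordinates $t_1,\dots,t_n$ generating $I$ and any extension $\eta_0$. Then
$\eta=\sum_{|\alpha|\leq r}(-t)^\alpha\nabla^\alpha\eta_0/\alpha!$
has this property, and uniqueness holds because $r!$ is invertible. This trivializes $\mathcal H|_{x_r}$, compatibly with base change.

Let $U\subseteq\mathcal H_x$ be a complement of $\mathcal F_x$. In the trivialization above, $\mathcal F|_{x_r}$ is the graph of a homomorphism from $\mathcal F_x$ to $U$. So we obtain a morphism to a vector bundle,
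\[
\tau_U:x_r\longrightarrow\Hom(\mathcal F_x,U).
\]
Over $\bC$, the target is an affine chart of the Grassmannian, and $\tau_U$ is the $r$-jet of a local inverse of $\pi$.

\begin{lemma}\label{linear}
Let $p>r$, let $x\in\sA^{\ord}(\bF)$, and let $\sT\subseteq\sA_\bF^{/x}$ be a formal subtorus. There are a complement $U$ and a linear subspace $\Lambda\subseteq\Hom(\mathcal F_x,U)$ of dimension $\dim\sT$ such that $\sT\cap x_r=\tau_U^{-1}(\Lambda)$.
\end{lemma}
\begin{proof}
Let $U$ be spanned by the $a_i$ of (ST2). Since $p>r$, the logarithm is defined on $1+I$ modulo $I^{r+1}$, and it is a homomorphism. The sections $a_i$ and $b_i-\sum_j(\log q_{ij})a_j$ are horizontal in the sense above. Hence $\tau_U$ is the matrix $(\log q_{ij})$.

The subtorus $\sT$ is defined by the equations $\chi=1$, where $\chi=\prod q_{ij}^{c_{ij}}$ runs over a saturated $\bZ_p$-submodule of the characters of the torus with coordinates $q_{ij}$. On $x_r$, the functions $\chi-1$ and $\log\chi=\sum c_{ij}\log q_{ij}$ differ by a unit. So we may take $\Lambda=\Lie\sT$.
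\end{proof}

\subsection{Ax--Schanuel at finite order}
Let $R\subseteq\bC$ be a finitely generated ring containing $1/N$. Let $\sV\subseteq\sA_R$ be a closed subscheme, and put $V=\sV_\bC$. Fix $z$ and $e$.

Let $Q$ be the $R$-scheme of finite type that parametrizes triples $(x,U,\Lambda)$. Here $x$ is a point of $\sV$, $U$ is a complement of $\mathcal F_x$, and $\Lambda$ is a linear subspace of $\Hom(\mathcal F_x,U)$. Put $d=\max(z,\dim\Lambda-e)$, which is a locally constant function on $Q$. Over $R[1/r!]$, define $Q_r\subseteq Q$ by the inequalities
\begin{equation}\label{Qr}
\length\big(\sV\cap x_j\cap\tau_U^{-1}(\Lambda)\big)\geq\binom{j+d}{d}\qquad(0\leq j\leq r)
\end{equation}
on geometric points. The intersections in \eqref{Qr} are the fibers of finite $Q$-schemes. Therefore $Q_r$ is closed.

We will use the following fact. A Noetherian local ring $(A,\mathfrak m)$ with infinite residue field has dimension at least $d$ if and only if
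\begin{equation}\label{HS}
\length(A/\mathfrak m^{j+1})\geq\binom{j+d}{d}\quad\text{for all }j.
\end{equation}
One direction follows from the degree of the Hilbert--Samuel polynomial. For the other, the associated graded ring contains $d$ algebraically independent linear forms.

\begin{proposition}\label{jetAS}
For some $r$, the image of $Q_r(\bC)$ in $V(\bC)$ is contained in $V[z,e]$.
\end{proposition}
\begin{proof}
The closed subsets $Q_{r,\bC}$ decrease, so they stabilize at some $r$. Let $(x,U,\Lambda)\in Q_r(\bC)$. Then \eqref{Qr} holds for every $j$.

Choose $\tilde x\in D$ above $x$, and let $\overline\Lambda$ be the closure of $\Lambda$ in the Grassmannian. By \eqref{HS}, the analytic set $\pi^{-1}(V)\cap\overline\Lambda$ has an irreducible component $Y$ through $\tilde x$ of dimension at least $d$. The Zariski closure $Z\subseteq V$ of $\pi(Y)$ contains $x$ and has dimension at least $d\geq z$. By Theorem~\ref{AS}, its defect is at most $\dim\Lambda-d\leq e$.
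\end{proof}

\section{Reduction of the Zilber--Pink loci}\label{s4}

\begin{theorem}\label{spread}
Let $R_0\subseteq\bC$ be a finitely generated ring containing $1/2N$, and let $\sV\subseteq\sA_{R_0}$ be a closed subscheme. Attach $\mathbf I$ and $O$ to $\sV_\bC$ as in \S\ref{s2}. There are an integer $r$ and a ring $R$, obtained from the subring $R_0O\subseteq\bC$ by inverting one nonzero element, with the following property.

For every homomorphism $R\to\bF$, every $z,e$, and every ordinary point $x$ of $X=\sV_\bF$, each of the conditions \textup{(a)}, \textup{(b)}, \textup{(c)} of Theorem~\ref{B} is equivalent to
\begin{enumerate}
\item[(d)] $x\in(\sV_{z,e})_\bF$.
\end{enumerate}
\end{theorem}
\begin{proof}
Choose $r$ as in Proposition~\ref{jetAS} for all of the finitely many pairs $(z,e)$, and invert $r!$ in $R_0O$. Consider the open part of $Q_r$ that does not map into $\sV_{z,e}$. It is of finite type, and its generic fiber is empty by Proposition~\ref{jetAS} and Lemma~\ref{generic}. So it becomes empty after one more element is inverted. This defines $R$.

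(a)$\Rightarrow$(b). Let $x\in Z\subseteq X\cap S$, where $S$ is special and $\dim Z\geq\max(z,\dim S-e)$. Torsion points of $\sA_W^{/x}$ reduce to the identity. So Theorem~\ref{Noot} shows that $S^{/x}$ is contained, as a set, in a finite union of formal subtori of dimension $\dim S$. A branch of $Z$ at $x$ has dimension $\dim Z$ and lies in one of these subtori.

(b)$\Rightarrow$(c). This is \eqref{HS}.

(c)$\Rightarrow$(d). We have $p>r$, because $r!$ is invertible in $R$. Lemma~\ref{linear} gives a point $(x,U,\Lambda)\in Q_r(\bF)$. By the choice of $R$, it maps into $\sV_{z,e}$.

(d)$\Rightarrow$(a). By \eqref{model}, we have $x=\iota(y_1,y_2)$, where $(y_1,y_2)$ lies on an irreducible closed
\[
Z'\subseteq\iota^{-1}X\cap(\sS_{1,\bF}\times\{y_2\}),\qquad \dim Z'\geq\max(z,\dim S_1-e).
\]
By Lemma~\ref{fiber}, $\iota(Z')$ has defect at most $e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
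Take $R_0\subseteq\overline\bQ$. Then $R\subseteq\overline\bZ[1/m']$ for some integer $m'$, so every place above a large prime gives a homomorphism $R\to\bF$. By Lemma~\ref{generic}, $\sV_{z,e}$ is a model of $V[z,e]$. Now use (a)$\Leftrightarrow$(d).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
The subschemes of complexity at most $\delta$ are the fibers of one family over an affine space $T$ over $\bZ[1/2N]$, whose coordinates are the coefficients of the equations.

Let $\Spec R_0\subseteq T$ be an integral closed subscheme that dominates $\Spec\bZ$. Embed $R_0$ in $\bC$ and apply Theorem~\ref{spread}. The image of $\Spec R\to\Spec R_0$ contains a dense open set, and the $\bF$-points of that set lift to $\Spec R$. By Noetherian induction, finitely many such rings $R$ cover $T(\bF)$ for all $p$ larger than some $p_0$.

Let $r$ be the largest of the corresponding integers. Enlarging $r$ preserves the equivalences, since (b) implies (c) for every $r$. Only finitely many closed sets $\sV_{z,e}$ occur, which gives the bound on the complexity. For the same reason, only finitely many splittings occur.
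\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
(1) Put $e=n-\dim V-1$ and $\Sigma=V[1,e]$. The closure of a component as in the statement has positive dimension and defect at most $e$. So the component lies in $\Sigma_\bF$ by Theorem~\ref{A}.

Suppose that $\Sigma=V$. Then $V=\iota(\sE_\iota)$ for a single splitting, with $\dim S_1\geq1$. The image of $\iota$ is special and contains $V$, so it is a component of $\sA_\bC$. The Siegel space is an irreducible symmetric domain, so $S_2$ is a point. But then $\dim V\geq n-e=\dim V+1$, which is absurd.

(2) By the proof of Theorem~\ref{B} and irreducibility, $X=\iota(\sE_{\iota,\bF})$ as a set, for $(z,e)=(1,0)$ and one of finitely many $\iota$. In particular $\dim S_1\geq1$. Since $e=0$ and $\sS_{1,\bF}$ is irreducible, the closed set $\sE_{\iota,\bF}$ is a union of whole fibers. So it has the form $\sS_{1,\bF}\times X_2$.
\end{proof}

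\section{Andr\'e--Oort modulo $p^k$}\label{s5}

\subsection{Detecting subtori}

\begin{lemma}\label{detect}
For every $\delta$ there is an $r$ with the following property. Let $p\nmid2N$, and let $X\subseteq\sA_\bF$ have complexity at most $\delta$. Then $X^{\tor}$ is closed in $X^{\ord}$. It contains every ordinary $x$ such that $\sT\cap x_r\subseteq X$ for some one dimensional formal subtorus $\sT$.
\end{lemma}
\begin{proof}
For $p>p_0$, this is Theorem~\ref{B} with $(z,e)=(1,0)$, where (b) says exactly that $x\in X^{\tor}$. It remains to treat a fixed $p$.

For $j\geq0$, let $J_j\subseteq T_\bF\times\sA_\bF^{\ord}$ be the set of pairs $(X,x)$ such that $\sT\cap x_j\subseteq X$ for some one dimensional $\sT$. Choose $a$ with $p^a>j$. Then $\sT\cap x_j$ is contained in $\sT[p^a]$, so it depends only on a rank one direct summand of $\mathscr C_x/p^a$. These summands form a finite \'etale cover of $\sA_\bF^{\ord}$. By (ST4), the schemes $\sT\cap x_j$ form a finite flat family over this cover. Containment in $X$ is a closed condition on such a family, so $J_j$ is closed.

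The sets $J_j$ decrease, so they stabilize at some $r$. Let $(X,x)\in J_r$. For each $j$, the lines in $\mathscr C_x$ with $\sT\cap x_j\subseteq X$ form a nonempty closed subset of the compact space $\mathbb P^{n-1}(\bZ_p)$. These subsets decrease, so they have a common point. Hence $x\in X^{\tor}$.
\end{proof}

\subsection{Differentiating congruences at canonical lifts}

Recall the following fact about Witt vectors. Let $A$ be a $p$-torsion free ring with a lift $\varphi$ of Frobenius. There is a functorial homomorphism $s:A\to W(A/p)$ that lifts the projection and intertwines $\varphi$ with the Witt vector Frobenius. For a homomorphism $\rho$ from $A$ to a perfect field $L$ of characteristic $p$, the composite $W(\rho)\circ s$ is the unique Frobenius equivariant lift $A\to W(L)$ of $\rho$.

Now let $A$ be the coordinate ring of an $n$-dimensional formal torus over $W$. Let $\varphi$ act as the Frobenius on $W$ and raise characters to the $p$-th power. Let $\rho:A\to\bF[[t]]$ be a surjective local homomorphism of $W$-algebras, and let $L$ be the perfection of $\bF((t))$. Write
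\[
a:A\longrightarrow W(\bF[[t]])\subseteq W(L)
\]
for the equivariant lift. It is $W$-linear, and $a(q)=[\rho(q)]$ for every character $q$.

For $G\in A$, let $\nu(G)$ be the $p$-adic valuation of $a(G)$ in $W(L)$. This is the index of the first nonzero Witt component of $a(G)$. Setting $t=0$ gives
\begin{equation}\label{origin}
v_p(G(1))\geq\nu(G),
\end{equation}
where $G(1)\in W$ is the value of $G$ at the identity.

\begin{lemma}\label{key}
There is a basis $q_1,\dots,q_n$ of the characters such that $\theta=q_1\,\partial/\partial q_1$ satisfies
\[
\nu(G)\leq2\nu(\theta G)+n-1\qquad\text{for all }G\in A.
\]
\end{lemma}
\begin{proof}
\emph{Step 1: the basis.} The $\bZ_p$-module $1+t\bF[[t]]$ is torsion free and $p$-adically separated. So the saturation in it of the image of the character lattice is free of some finite rank $m\leq n$. By the theory of elementary divisors, there are a basis $u_1,\dots,u_m$ of this saturation and a basis $q_1,\dots,q_n$ of the characters with
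\[
\rho(q_i)=u_i^{p^{e_i}}\ \ (i\leq m),\qquad \rho(q_i)=1\ \ (i>m).
\]
As $\rho$ is surjective, not every $\rho(q_i)$ is a $p$-th power. We may therefore assume $e_1=0$.

By saturation, no product $\prod u_i^{c_i}$ with $(c_i)\not\equiv0\pmod p$ is a $p$-th power. Hence the logarithmic derivatives $\omega_i=u_i'/u_i$ are linearly independent over $\bF_p$.

Put $\theta_i=q_i\,\partial/\partial q_i$ and
\[
h=\min_{i\leq m}\big(e_i+\nu(\theta_iG)\big)\leq\nu(\theta G).
\]
We may assume that $h$ is finite. It suffices to derive a contradiction from $\nu(G)\geq2h+m$.

\emph{Step 2: comparison with a lift that can be differentiated.} Let $C=W[[t]]$, with the Frobenius lift $t\mapsto t^p$, and let $c:C\to W(L)$ be the equivariant lift of $C\to L$. Since $C/p$ injects into $L$, we have $c^{-1}(p^lW(L))=p^lC$ for all $l$.

Choose lifts $\tilde u_i\in1+tC$ of the $u_i$. Define a continuous $W$-algebra map $\tilde\rho:A\to C$ by $q_i\mapsto\tilde u_i^{p^{e_i}}$ for $i\leq m$ and $q_i\mapsto1$ for $i>m$. For $j\geq0$, set
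\[
a_j=a\circ\varphi^j,\qquad b_j=c\circ\tilde\rho\circ\varphi^j.
\]
These two homomorphisms agree on $W$, and $a_0\equiv b_0\pmod p$. Since $\varphi(H)\in H^p+pA$ for all $H\in A$, induction gives
\begin{equation}\label{close}
a_j\equiv b_j\pmod{p^{j+1}}.
\end{equation}
Consequently $b_j-a_j$, taken modulo $p^{2j+2}$, is a derivation of $A$ over $W$.

The $q_i$ form a $p$-basis of $A/p$. So modulo any power of $p$, the module $\Omega_{A/W}$ is free on the $dq_i/q_i$, and $dG=\sum_i\theta_iG\,dq_i/q_i$. It follows that
\begin{equation}\label{taylor}
b_j(G)\equiv a_j(G)+\sum_{i\leq m}a_j(\theta_iG)\,y_i\pmod{p^{2j+2}},
\end{equation}
where
\[
y_i=\big(c(\tilde u_i)/[u_i]\big)^{p^{j+e_i}}-1\in p^{j+e_i+1}W(L).
\]
The map $a_j$ is $a$ followed by the $j$-th power of the Frobenius automorphism of $W(L)$. So $a_j(H)$ has valuation $\nu(H)$ for every $H$.

Now let $h\leq j\leq h+m-1$. Then $j+h+1\leq\nu(G)$ and $j+h+1\leq2j+2$. So \eqref{taylor} shows that
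\[
\tilde\rho(\varphi^jG)\in p^{j+h+1}C.
\]

\emph{Step 3: differentiation.} Apply $d/dt$ to the last relation and divide by $p^j$. This gives
\[
\sum_{i\leq m}p^{e_i}\,\tilde\rho(\varphi^j\theta_iG)\,\tilde u_i'/\tilde u_i\in p^{h+1}C.
\]
Apply $c$. Since $j\geq h$, we may use \eqref{close} to replace $b_j$ by $a_j$. Let $\alpha_i\in L$ be the residue of $p^{e_i-h}a(\theta_iG)$. By the definition of $h$, the $\alpha_i$ are not all zero. Dividing by $p^h$ and reducing modulo $p$, we obtain
\[
\sum_{i\leq m}\alpha_i^{p^j}\omega_i=0\qquad(h\leq j\leq h+m-1).
\]
Let $\beta_1,\dots,\beta_l$ be an $\bF_p$-basis of the span of the $\alpha_i$, so that $1\leq l\leq m$. Write $\alpha_i=\sum_\mu\gamma_{i\mu}\beta_\mu$ with $\gamma_{i\mu}\in\bF_p$. The Moore matrix $(\beta_\mu^{p^j})$, for $h\leq j<h+l$, is invertible. Hence $\sum_i\gamma_{i\mu}\omega_i=0$ for every $\mu$. This contradicts the independence of the $\omega_i$.
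\end{proof}

\subsection{Proof of Theorem~\ref{D}}

Take $r$ from Lemma~\ref{detect} and put
\[
k=2^r(n+r).
\]
Take $p_0$ from Theorem~\ref{B}, and enlarge it so that $p_0\geq r+1$.

(1) The set $X^{\tor}$ is closed by Lemma~\ref{detect}. For the finiteness, it suffices to work on an affine open $\Spf B$ of the $p$-adic completion of the ordinary locus. Let $\mathfrak a\subseteq B$ be the inverse image of the ideal of $\sX$. By (ST3), we have a homomorphism $s:B\to W(B/p)$, and the canonical lift of an $\bF$-point $x$ is $W(x)\circ s$. Hence the points whose canonical lift lies on $\sX$ form a closed set. It is defined by the first $k$ Witt components of the elements $s(G)$, for $G\in\mathfrak a$.

Suppose that this set has infinitely many points outside $X^{\tor}$. Then it contains an irreducible curve $Z$ with a smooth point $x\notin X^{\tor}$. Let $A$ be the coordinate ring of $\sA_W^{/x}$, and let $\rho:A\to\bF[[t]]$ be the restriction to $Z^{/x}$. The first $k$ components of $s(G)$ vanish on $Z$. By the functoriality of $s$, we get $\nu(G)\geq k$ for all $G\in\mathfrak a$.

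Take $q_1,\dots,q_n$ and $\theta$ from Lemma~\ref{key}. That lemma says that applying $\theta$ at most halves the quantity $\nu+n-1$. So for $G\in\mathfrak a$ and $i\leq r$,
\[
\nu(\theta^iG)\geq2^{-i}(k+n-1)-(n-1)\geq r+1.
\]
Let $\sT$ be the subtorus $q_2=\dots=q_n=1$. The coefficient of $(q_1-1)^j$ in $G(q_1,1,\dots,1)$ is the value at the identity of
\[
\frac1{j!}\,\theta(\theta-1)\cdots(\theta-j+1)G.
\]
For $j\leq r$, it has valuation at least $r+1-v_p(j!)\geq1$, by \eqref{origin}. The reductions of the elements of $\mathfrak a$ generate the ideal of $X$. Hence $\sT_\bF\cap x_r\subseteq X$. Lemma~\ref{detect} now gives $x\in X^{\tor}$, a contradiction.

(2) The equality $X^{\tor}=X[1,0]^{\ord}$ is the equivalence (a)$\Leftrightarrow$(b) of Theorem~\ref{B}. Let $\tilde x$ be a CM point on $\sX$ with ordinary reduction $x$, and suppose that it is not the canonical lift. By (1), it suffices to show that $x\in X^{\tor}$.

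By (ST1), $\tilde x$ is a torsion point of exact order $p^a$ with $a\geq1$. In a suitable basis of the characters, it is $(\zeta,1,\dots,1)$, where $\zeta$ is a primitive $p^a$-th root of unity. For $G\in\mathfrak a$ we have
\[
G(\tilde x)\in W[\zeta]\cap p\overline W=pW[\zeta],\qquad
W[\zeta]/p=\bF[q_1]/(q_1-1)^{p^{a-1}(p-1)}.
\]
Since $p-1\geq r+1$, the subtorus $\sT$ given by $q_2=\dots=q_n=1$ satisfies $\sT_\bF\cap x_r\subseteq X$. Lemma~\ref{detect} gives $x\in X^{\tor}$. \qed

\end{document}
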